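\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.4cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\sR}{{}^{*}\R}
\newcommand{\Tan}{T_{\mathrm{an}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
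\newcommand{\sub}{\subseteq}
\newcommand{\fun}{\longrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\LL}{L}

\title{The universal volume in subanalytic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Grothendieck semiring of definable sets of finite volume, up to definable bijections of Jacobian determinant $\pm1$, in an arbitrary model of the theory of the real field with restricted analytic functions. The main result is that Lebesgue measure embeds this semiring into a polynomial ring of logarithms. In classical terms, two globally subanalytic families of subsets of $\R^n$ have the same finite volumes if and only if, up to null sets, there is a subanalytic family of volume-preserving bijections between them. No auxiliary sets are added and the dimension is not raised. This proves the subanalytic analogue, with parameters, of the geometric Kontsevich--Zagier conjecture. Combining the same calculus with a theorem of Huber and W\"ustholz, we also prove the geometric conjecture itself for plane regions.
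\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the theory of Hrushovski and Kazhdan \cite{HK}, the integral of a definable set is its class in a Grothendieck semiring, and the task is to compute that semiring. Yin \cite{Yin1} carried this program over to power-bounded o-minimal fields with a $T$-convex valuation, the model case being $\R((t^{\Q}))$ with restricted analytic functions. He treated sets without volume forms and obtained a generalized Euler characteristic. Volume forms were added in \cite{Yin2}, and Stout and Vermeulen \cite{SV} have extended the theory to Hensel minimal fields.

In these theories the Jacobian of a change of variables enters only through its leading term or its valuation. Once the valuation is in the language, exact volume is lost anyway: the map that fixes the infinitesimals of $[0,1]$ and moves every other point by $t$ is a definable bijection onto $[0,1+t]$ with derivative $1$.

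We therefore leave the valuation out of the language. Call two definable subsets of $R^n$ \emph{equidecomposable} if, after removing subsets of dimension less than $n$, there is a definable $C^1$ bijection between them with Jacobian determinant $\pm1$. This relation was singled out for o-minimal fields by Hrushovski, Peterzil and Pillay \cite{HPP}; see also \cite{MS}. To find its invariants is Hilbert's third problem with curved pieces. For semialgebraic sets over the real algebraic numbers, the assertion that volume is the only invariant is a geometric form of the period conjecture of Kontsevich and Zagier \cite{KZ}; see Cresson and Viu-Sos \cite{CV}. We solve the problem for globally subanalytic sets, in every dimension and with arbitrary parameters (Theorem~\ref{thm:fam}):

\begin{quote}\itshape
Let $X,Y\sub S\times\R^n$ be globally subanalytic families of sets of finite volume. Then $\vol X_s=\vol Y_s$ for all $s\in S$ if and only if there is a globally subanalytic family of equidecompositions $X_s\fun Y_s$.
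\end{quote}

This is deduced from a computation in nonarchimedean fields. Let $R$ be a model of the theory $\Tan$ of the real field with restricted analytic functions. Let $\V_n$ be the semigroup of equidecomposability classes of definable subsets of $R^n$ of finite volume. Let $\cL(R)$ be the ring obtained from $R$ by freely adjoining the missing logarithms. It is a polynomial ring with one variable for each element of a $\Q$-basis of the value group. We show that volume is an injective homomorphism
\[
\vol:\V_n\fun\cL(R),
\]
and that it identifies the groupification of $\V_n$ with the polynomials of degree less than $n$ (Theorem~\ref{thm:main}). For $R=\R((t^{\Q}))$ it is an isomorphism of ordered semigroups (Theorem~\ref{thm:rk1}):
\[
\V_n\;\cong\;\{\,p\in R[\log(1/t)] : p\ge0,\ \deg p<n\,\}.
\]
So in these fields the universal integral is Lebesgue integration.

The main difficulty is that an identity in the Grothendieck group gives only $X+Z=Y+Z$ for some $Z$. Over the reals, an argument going back to Zylev \cite{Zyl} removes $Z$. In a family, $Z$ may be infinitely larger than $X$, and that argument does not apply. The proof has three steps.
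\begin{enumerate}[{Step} 1.]
\item We show that $Z$ can be removed if it is \emph{dominated} by both $X$ and $Y$, that is, if it fits into finitely many copies of each (Lemma~\ref{lem:cancel}). We develop the rules of integral calculus in a fixed dimension, using only sets dominated by a given one.
\item With these rules we express every $X$ as a signed sum of \emph{logarithmic boxes} dominated by $X$ (Proposition~\ref{prop:gen}). Signs cannot be avoided, since there are sets of volume $1-t\log(1/t)$.
\item We embed $R$ into a nonstandard real field in such a way that the logarithms are in general position (Lemma~\ref{lem:emb}). We deduce that sets of equal volume dominate each other (Lemma~\ref{lem:dom}) and have the same expression in boxes. Step~1 then finishes the proof.
\end{enumerate}

Step~1 also works for semialgebraic sets, and Cauchy's theorem can be proved by area-preserving maps of the plane. Together with the description of the linear relations between $1$-periods by Huber and W\"ustholz \cite{HW}, this gives a Wallace--Bolyai--Gerwien theorem for curved regions (Theorem~\ref{thm:plane}):

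\begin{quote}\itshape
Two semialgebraic subsets of the plane, defined over $\R\cap\Qb$ and of finite area, are semialgebraically equidecomposable over $\R\cap\Qb$ if and only if they have the same area.
\end{quote}

That subanalytic volumes are polynomials in subanalytic functions and their logarithms is due to Comte, Lion and Rolin \cite{LR2,CLR}. Cluckers and Miller \cite{CM} proved that such functions are stable under integration. Step~2 follows the pattern of their computations, with the added requirement that each move be a bijection, in the same dimension, between dominated sets. The measure itself was constructed by Kaiser \cite{Kai1,Kai2} for value groups of finite archimedean rank. What is new here is that it is a complete invariant.

The closest results of this kind known to us are two. Cluckers and Halupczok \cite{CH} show that equalities between $p$-adic volumes follow from a list of transformation rules. Ayoub \cite{Ay} proves a relative Kontsevich--Zagier conjecture for algebraic integrands, with Stokes' formula in arbitrarily many auxiliary variables. Both are statements about groups of formal integrals.

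Our proof depends on termwise integration of convergent power series, and we make no claim for other o-minimal theories. The semialgebraic problem in dimension three and higher remains open.

\section{Basic results in subanalytic fields}

\subsection{Some notation}

\begin{conv}
Definable sets may have parameters, and ``subanalytic'' means globally subanalytic, that is, definable in $\R_{\mathrm{an}}$. We use cell decomposition and generic differentiability \cite{vdD} freely. The letter $N$ denotes a standard positive integer whose value may change from one occurrence to the next.
\end{conv}

\begin{nota}
Let $R$ be a model of $\Tan$; see \cite{DMM}. It contains $\R$, and its definably closed subsets are elementary substructures. We write $R\la s\ra$ for the model generated over $R$ by a finite tuple $s$. Models of the form $\R\la s\ra$ are \emph{finitely generated}.

Let $\OO$ be the convex hull of $\R$ in $R$. Elements outside $\OO$ are \emph{infinite}. The value group $\Gamma=R^\times/\OO^\times$ is a $\Q$-vector space, which we write additively. It is ordered so that the class $\gamma(g)$ of $g>0$ increases with $g$. The functions $\log$ on $[1/N,N]$ and $\exp$ on $[-N,N]$ are definable.

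Let $\sR$ be a sufficiently saturated elementary extension of the real field equipped with all its relations. An elementary embedding $R\fun\sR$ assigns to each definable $X\sub R^n$ a Lebesgue measure $\vol^*X\in\sR\cup\{\infty\}$. Two positive elements of $\sR$ are \emph{commensurable} if their ratio lies in some $[1/N,N]$.
\end{nota}

We need three known results. The first is a case of the Wilkie inequality.

\begin{fact}[{\cite[Corollary~5.6]{vdD2}}]\label{fact:wilkie}
The value group of $\R\la s_1,\dots,s_m\ra$ has $\Q$-dimension at most $m$.
\end{fact}

\begin{fact}[\cite{CLR}]\label{fact:clr}
If $X\sub\R^m\times\R^n$ is subanalytic, then so is the set of $s\in\R^m$ such that $X_s$ has finite Lebesgue measure.
\end{fact}

Hence the condition $\vol^*X\ne\infty$ does not depend on the embedding, and it is definable in families. We then say that $X$ has \emph{finite volume}.

The third result is the preparation theorem of Lion and Rolin \cite{LR1} (see also \cite{CM}), transferred to $R$.

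\begin{fact}\label{fact:prep}
Let $f_1,\dots,f_k$ be positive definable functions on a definable set $J\sub R$. Apart from finitely many points, $J$ is a finite disjoint union of open intervals, on each of which
\[
f_j(x)=c_j\,w^{q_j}\,U_j(e,A/w,Bw),\qquad w=|x-\theta|^{1/p}.
\]
Here $p\ge1$ and the $q_j$ are integers, $c_j,A,B,\theta\in R$, $e\in R^m$, and $\theta$ is outside the interval. The point $(e,A/w,Bw)$ stays in $[-1,1]^{m+2}$. Each $U_j$ is real analytic and positive on a neighborhood of this cube.
\end{fact}

\subsection{Functions of one variable}

\begin{defn}
For $0\le a<b$ in $R$, let $\cA=\cA(a,b)$ be the ring of functions on $(a,b)$ of the form
\[
y\longmapsto F(e,a/y,y/b),
\]
where $e$ is a finite tuple from $[-1,1]\sub R$ and $F$ is a real power series converging on a polydisc of radius greater than $1$.
\end{defn}

Each element of $\cA$ is definable, is bounded by some $N$, and extends continuously to $[a,b]$. The ring $\cA$ is closed under $\exp$.

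\begin{lem}\label{lem:prep}
Let $f,g_1,\dots,g_k$ be positive definable functions on $J\sub R$. Apart from finitely many points, $J$ is a finite disjoint union of images of definable $C^1$ injections $\tau:(a,b)\fun J$, with $0\le2a\le b<\infty$, such that
\[
(f\circ\tau)\,|\tau'|=c\,y^{q-1}e^{V},\qquad g_j\circ\tau=c_j\,y^{q_j}e^{V_j},
\]
where $c,c_j>0$, $q,q_j\in\Z$ and $V,V_j\in\cA(a,b)$.
\end{lem}

\begin{proof}
Apply Fact~\ref{fact:prep} and take $w$ as the variable. If the range of $w$ is unbounded, cut it in two and replace $w$ by $1/w$ on the unbounded part. The pullback of $f\,dx$ and the functions $g_j$ are now monomials in $w$ times units $U$, on a bounded interval. The finitely many functions $\log U$ extend holomorphically to a complex neighborhood of the cube. Fix a real $\delta>0$ that is small relative to this neighborhood.

Consider the subinterval $(a,b)$ on which $|A/w|<\delta$ and $|Bw|<\delta$. There
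\[
A/w=(A/a)(a/w),\qquad Bw=(Bb)(w/b),
\]
with $|A/a|,|Bb|\le\delta$. (If $a=0$ then $A=0$.) Let $e_0$ be the standard part of $e$. Expanding at $(e_0,0,0)$ shows that $\log U\in\cA(a,b)$. So this subinterval is as required if $b\ge2a$.

Every remaining part is an interval with positive endpoints whose ratio is at most $N$. Cut it into finitely many intervals $(w_1,w_2)$ with $\kappa=w_2/w_1-1\le\delta$. On each of them substitute $w=w_1(1+\kappa y)$ with $y\in(0,1)$. Expanding at the standard part of $(e,A/w_1,Bw_1)$ shows that $\log U\in\cA(0,1)$. Also $\log(1+\kappa y)\in\cA(0,1)$. We obtain the required form with $a=0$, $b=1$, $q=1$ and $q_j=0$.
\end{proof}

\begin{lem}\label{lem:anti}
Let $q\in\Z$ and $\phi\in y^q\cA$. Then $\phi=\phi_0+y\psi'$, where $\phi_0,\psi\in y^q\cA$ and $\phi_0$ is constant.
\end{lem}

\begin{proof}
Write $\phi=y^qF(e,a/y,y/b)$ with $F=\sum F_{\mu ij}E^\mu X^iY^j$. The operator $y\,d/dy$ acts on the series by multiplying $F_{\mu ij}$ by $q-i+j$. Let $F_0$ consist of the terms with $q-i+j=0$. Let $F_1$ consist of the other terms, each divided by $q-i+j$. Both series converge absolutely wherever $F$ does. They define $\phi_0$ and $\psi$, and $\phi_0$ has derivative $0$.
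\end{proof}

\subsection{Logarithms}

\begin{defn}
Let $\cL(R)$ be the commutative $R$-algebra generated by symbols $\Log g$, for $g>0$ in $R$, subject to
\[
\Log(gg')=\Log g+\Log g',\qquad \Log u=\log u\quad\text{for positive }u\in\OO^\times.
\]
\end{defn}

Suppose that the $\gamma(g_i)$ form a $\Q$-basis of $\Gamma$. Then every $g>0$ is uniquely a product $u\prod g_i^{q_i}$ with $u\in\OO^\times$ and $q_i\in\Q$. So $\cL(R)$ is the polynomial ring over $R$ in the $\Log g_i$, and its degree filtration does not depend on the basis. If $R_0\sub R$ is a submodel, then $\cL(R_0)\sub\cL(R)$.

\begin{nota}\label{nota:basis}
Let $R$ be finitely generated. By Fact~\ref{fact:wilkie}, the convex subgroups of $\Gamma$ form a finite chain $0=\Gamma_0\subset\dots\subset\Gamma_m=\Gamma$. Choose positive infinite elements $g_1,\dots,g_r$ such that the $\gamma(g_i)$ form a basis of $\Gamma$ that contains a basis of each $\Gamma_k$. The \emph{level} $k(i)$ is the least $k$ with $\gamma(g_i)\in\Gamma_k$. Note that $g_i\le g_j^N$ for some $N$ whenever $k(i)\le k(j)$.
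\end{nota}

\begin{lem}\label{lem:emb}
There is an elementary embedding $R\fun\sR$ such that the elements $\ell_i=\log g_i\in\sR$ have the following properties.
\begin{enumerate}[(1)]
\item They are algebraically independent over $R$.
\item Let $c,c'\in R$ be positive. If the monomials $c\ell^\beta$ and $c'\ell^{\beta'}$ are commensurable, then $c/c'\in\OO^\times$, and $\beta$, $\beta'$ have the same total degree on each level.
\end{enumerate}
\end{lem}

\begin{proof}
Embed each archimedean group $\Gamma_k/\Gamma_{k-1}$ into $\R$, and let $x_i>0$ be the image of $\gamma(g_i)$ for $k=k(i)$. Choose a positive infinite $\xi\in\sR$. Choose real numbers $1<e_1<\dots<e_m$ and $d_1,\dots,d_r\in(0,1)$ that together are linearly independent over $\Q$. Put
\[
\ell_i=x_i\,\xi^{e_{k(i)}}+\xi^{d_i},\qquad g_i^*=\exp\ell_i .
\]
For every nonzero $(q_i)\in\Q^r$, the sum $\sum q_i\ell_i$ has the sign of $\sum q_i\gamma(g_i)$, and its absolute value exceeds $\xi$. So the values of the $g_i^*$ are independent and are ordered in the same way as those of the $g_i$.

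We claim that $g_i\mapsto g_i^*$ is elementary. Suppose that this holds for the first $i$ elements. By Fact~\ref{fact:wilkie}, each positive element of $\R\la g_1,\dots,g_i\ra$ is a unit of $\OO$ times a monomial in $g_1,\dots,g_i$ with rational exponents. The value of $g_{i+1}$ differs from the values of all these monomials. So its cut is determined by comparing it with them, and the same is true of $g_{i+1}^*$. The two cuts therefore correspond, and the claim follows by o-minimality.

By saturation, the map extends to an elementary embedding of $R$. Under this embedding, every infinitesimal of $R$ is less than $Ne^{-\xi}$ in absolute value.

The $\xi^{e_k}$ and $\xi^{d_i}$ are algebraically independent over $\R$, and hence so are the $\ell_i$. Moreover, a nonzero element of $\R[\ell]$ has absolute value between $\xi^{-N}$ and $\xi^N$. Take a nonzero polynomial over $R$ and divide it by a coefficient of largest absolute value. The result is a nonzero real polynomial plus a polynomial with infinitesimal coefficients. Its value at $\ell$ is therefore not $0$. This proves (1).

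In (2), $c/c'$ lies between $\xi^{-N}$ and $\xi^N$, so it belongs to $\OO^\times$. Since $\ell^\beta$ is commensurable with $\xi^{\sum\beta_ie_{k(i)}}$, the rest follows from the independence of the $e_k$.
\end{proof}

\section{Grothendieck semirings}

\subsection{The categories of definable sets}\label{ss:cat}

In this subsection and the next, $R$ is either a model of $\Tan$ or the ordered field $\R\cap\Qb$. In the second case finite volume has its usual meaning. Fix $n\ge1$. Definable subsets of $R^n$ of dimension less than $n$ are \emph{null}, and we discard them without comment.

\begin{defn}
Consider the groupoid whose objects are the finite disjoint unions of definable subsets of $R^n$ of finite volume, and whose morphisms are the equidecompositions. Let $\V_n$ be the semigroup of its isomorphism classes under disjoint union. We denote a set and its class by the same letter.

Write $X\le Y$ if $Y=X+Z$ for some $Z$. Say that $X$ is \emph{dominated} by $Y$, written $X\lesssim Y$, if $X\le NY$ for some $N$. Write $X\asymp Y$ if $X\lesssim Y\lesssim X$.
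\end{defn}

Taking preimages under an equidecomposition gives the \emph{refinement property}: if $W\le X+Y$, then $W=W'+W''$ with $W'\le X$ and $W''\le Y$.

\begin{nota}
Let $d\le n-1$, and let $f\ge0$ be a definable function on $D\sub R^d$. We write $\la D,f\ra$ for the class of
\[
\{(x,u,z)\in D\times(0,1)^{n-1-d}\times R: 0<z<f(x)\},
\]
provided that this set has finite volume. In particular $\la D\times(0,1),f\ra=\la D,f\ra$ when $d\le n-2$.
\end{nota}

\begin{lem}\label{lem:rules}
\leavevmode
\begin{enumerate}[(1)]
\item The class $\la D,f\ra$ is additive in $D$ and in $f$.
\item If $\tau:D'\fun D$ is a definable bijection between subsets of $R^d$, with Jacobian determinant $J\tau$, then $\la D,f\ra=\la D',(f\circ\tau)|J\tau|\ra$.
\item Every element of $\V_n$ is a finite sum of classes $\la D,f\ra$.
\end{enumerate}
\end{lem}

\begin{proof}
Additivity in $D$ is clear. The shear $z\mapsto z-f(x)$ gives additivity in $f$. For (2), use $(x,u,z)\mapsto(\tau(x),u,z/|J\tau(x)|)$. For (3), decompose into cells and apply a shear to each open cell. Such a cell has bounded fibers in the last coordinate, since its volume is finite.
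\end{proof}

For $\lambda>0$ in $R$, multiplying the last coordinate by $\lambda$ conjugates equidecompositions to equidecompositions. So it induces an endomorphism $X\mapsto\lambda X$ of $\V_n$, with $\lambda\la D,f\ra=\la D,\lambda f\ra$. By Lemma~\ref{lem:rules}, $(\lambda+\mu)X=\lambda X+\mu X$. In particular $NX$ is the $N$-fold sum, and $\V_n$ is uniquely divisible.

The following is a variant of Zylev's cancellation theorem.

\begin{lem}\label{lem:cancel}
If $X+Z=Y+Z$, $Z\lesssim X$ and $Z\lesssim Y$, then $X=Y$.
\end{lem}

\begin{proof}
Choose $N$ with $Z\le NX$ and $Z\le NY$, and put $Z'=Z/2N$. Then $X/2N+Z'=Y/2N+Z'$. Applying this $N$ times gives $X/2+Z'=Y/2+Z'$. Write $X/2=Z'+W$. Then
\[
X=X/2+Z'+W=Y/2+Z'+W=Y/2+X/2.
\]
By symmetry, $Y$ is equal to the same class.
\end{proof}

\subsection{Dominated integrals}

\begin{defn}
For $A\in\V_n$, let $\G(A)$ be the groupification of the semigroup $\{X:X\lesssim A\}$. Thus $X=Y$ in $\G(A)$ means that $X+Z=Y+Z$ for some $Z\lesssim A$. If $A\lesssim A'$, there is a natural homomorphism $\G(A)\fun\G(A')$.

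A definable function $f$ on $D$ is \emph{$A$-integrable} if $\la D,|f|\ra\lesssim A$. In that case we put
\[
\la D,f\ra=\la D,f^+\ra-\la D,f^-\ra\in\G(A).
\]
\end{defn}

Parts (1) and (2) of Lemma~\ref{lem:rules} remain true in $\G(A)$ for $A$-integrable functions. For additivity in $f$, use $(f+g)^++f^-+g^-=(f+g)^-+f^++g^+$.

\begin{lem}[Newton--Leibniz]\label{lem:NL}
Let $\alpha<\beta$ be definable functions on $D\sub R^d$, where $d\le n-2$, and let $\Omega=\{(x,y):x\in D,\ \alpha(x)<y<\beta(x)\}$. Let $\Psi(x,y)$ be definable and continuous in $y$ on $[\alpha(x),\beta(x)]$. If $\partial_y\Psi$ is $A$-integrable on $\Omega$, then $\Psi(x,\beta(x))-\Psi(x,\alpha(x))$ is $A$-integrable on $D$, and in $\G(A)$
\[
\la\Omega,\partial_y\Psi\ra=\la D,\Psi(x,\beta(x))-\Psi(x,\alpha(x))\ra .
\]
If $\partial_y\Psi\ge0$, this equality holds in $\V_n$.
\end{lem}

\begin{proof}
After partitioning $D$, there are definable functions $\alpha=\alpha_0<\dots<\alpha_m=\beta$ such that, on each band $\Omega_i$ between $\alpha_{i-1}$ and $\alpha_i$, the function $\Psi$ is $C^1$ and $\partial_y\Psi$ has constant sign. Put $\Delta_i(x)=\Psi(x,\alpha_i(x))-\Psi(x,\alpha_{i-1}(x))$. If the sign is not zero, the substitution
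\[
y\longmapsto\bigl(\Psi(x,y)-\Psi(x,\alpha_{i-1}(x))\bigr)/\Delta_i(x)\in(0,1)
\]
gives $\la\Omega_i,|\partial_y\Psi|\ra=\la D,|\Delta_i|\ra$ in $\V_n$. If the sign is zero, both sides vanish. Now add these identities with their signs.
\end{proof}

\subsection{Logarithmic boxes}

From here until the end of Section~\ref{sec:vol}, $R$ is a model of $\Tan$.

\begin{nota}
Let $g_1,\dots,g_k\ge1$ be definable functions on $D\sub R^d$, with $d+k\le n-1$. We put
\[
\la D,f\LL(g_1)\cdots\LL(g_k)\ra=\Bigl\la\{(x,u):x\in D,\ 1<u_j<g_j(x)\text{ for all }j\},\ \frac{f(x)}{u_1\cdots u_k}\Bigr\ra .
\]
So $\LL(g)$ stands for the logarithm of $g$, represented by one more variable.
\end{nota}

\begin{lem}\label{lem:log}
The factors $\LL(g_j)$ commute, and the following rules may be applied to any one of them in $\V_n$.
\begin{enumerate}[(1)]
\item $\LL(gg')=\LL(g)+\LL(g')$ for $g,g'\ge1$, and $\LL(g^q)=q\LL(g)$ for rational $q>0$.
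\item If $g\le N$, then $\LL(g)$ may be replaced by the definable function $\log g$.
\item $\LL(g)\le\varepsilon^{-1}g^{\varepsilon}$ for rational $\varepsilon>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Permutations of coordinates are equidecompositions. For (1), cut at $u=g$ and substitute $u\mapsto u/g$; for the second formula substitute $u\mapsto u^q$. For (2), substitute $u\mapsto\log u/\log g$. For (3), use $1/u\le u^{\varepsilon-1}$ and Lemma~\ref{lem:NL}.
\end{proof}

\begin{rem}[Monotonicity]\label{rem:mono}
It follows that each of the following operations turns $\la D,f\prod\LL(g_j)\ra$ into a class dominated by it:
\begin{itemize}
\item replacing $f$ by a function $0\le f'\le Nf$;
\item replacing $g_j$ by a function $1\le g_j'\le g_j^N$;
\item deleting a factor $\LL(g_j)$ with $g_j\ge2$.
\end{itemize}
\end{rem}

\begin{defn}
A \emph{logarithmic box}, or simply a \emph{box}, is a class $c\LL(g_1)\cdots\LL(g_k)$ with $d=0$, where $c>0$, $g_j\ge2$ and $k\le n-1$. Let $\G_0(A)$ be the subgroup of $\G(A)$ generated by the boxes dominated by $A$.

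A class $X$ is \emph{reducible} if $X\in\G_0(X)$ and $X\asymp B$ for some finite sum of boxes $B$.
\end{defn}

Finite sums of reducible classes are reducible. We shall prove that every class is reducible, starting with a special integral in one variable.

Let $0\le2a\le b$, $b>0$, $c>0$ and $q\in\Z$. Let $H$ be a product of $m$ factors $\LL(h)$ with constants $h\ge2$. Put
\[
P=\LL(2y/a),\qquad Q=\LL(2b/y),\qquad I_{ij}(\phi)=\la(a,b),\ y^{-1}\phi\,HP^iQ^j\ra .
\]
Here $m+i+j\le n-2$, and $i=0$ if $a=0$.

\begin{lem}\label{lem:special}
Suppose that $M=I_{ij}(cy^q)$ has finite volume. Then $M\asymp B$ for a finite sum of boxes $B$, and $I_{ij}(\phi)\in\G_0(M)$ for every $\phi\in cy^q\cA(a,b)$.
\end{lem}

\begin{proof}
Note that if $a=0$ then $q>0$, since $M$ has finite volume. Note also that $|\phi|\le Ncy^q$, so $I_{ij}(\phi)$ is defined in $\G(M)$.

\emph{Constant integrands.} Let $a>0$. After rescaling its variables, the class
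\[
\la(a,b),\ y^{-1}\LL(y/a)^{i'}\LL(b/y)^{j'}\ra
\]
is the integral of the reciprocal of the product of the coordinates over the region where $a<u_l<y<w_{l'}<b$ for all $l\le i'$ and $l'\le j'$. Ordering the coordinates cuts the cube $(a,b)^{i'+j'+1}$ into $(i'+j'+1)!$ congruent pieces, and $i'!\,j'!$ of them form this region. So the class equals
\[
\frac{i'!\,j'!}{(i'+j'+1)!}\,\LL(b/a)^{i'+j'+1}.
\]
The same holds with the factor $H$ present. We have $P=\log2+\LL(y/a)$ and $Q=\log2+\LL(b/y)$. Hence, for a constant $c_0>0$, the class $I_{ij}(c_0)$ is a finite sum of boxes in $\V_n$.

\emph{The ends.} Put $B_b=cb^qH\LL(2b/a)^i$. On $(b/2,b)$ we have $b^q\le Ny^q$ and, if $a>0$, also $2b/a\le(2y/a)^2$. By Remark~\ref{rem:mono},
\[
(\log2)B_b=\la(b/2,b),\ y^{-1}cb^qH\LL(2b/a)^i\ra\lesssim M.
\]
If $a>0$, the same argument on $(a,2a)$ gives $B_a=ca^qH\LL(2b/a)^j\lesssim M$.

\emph{The first assertion.} If $q=0$, then $M$ is itself a sum of boxes. Suppose that $q>0$. Bound $P$ by $\LL(2b/a)$, and bound $Q^j$ by $N(b/y)^{1/2}$ using Lemma~\ref{lem:log}(3). Integrating $y^{q-1}(b/y)^{1/2}$ by Lemma~\ref{lem:NL} gives $M\lesssim B_b$, and so $M\asymp B_b$. If $q<0$, the substitution $y\mapsto ab/y$ shows in the same way that $M\asymp B_a$.

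\emph{The second assertion.} We use induction on $i+j$. By Lemma~\ref{lem:anti}, write $\phi=\phi_0+y\psi'$ with $\phi_0,\psi\in cy^q\cA$ and $\phi_0$ constant. If $a=0$, then $\phi_0=0$ and $\psi(0)=0$, because $q>0$. If $a>0$, then $I_{ij}(|\phi_0|)$ is a sum of boxes and is dominated by $M$. In both cases $I_{ij}(\phi_0)\in\G_0(M)$.

It remains to treat $I_{ij}(y\psi')$. Represent $P^i$ by variables $u_1,\dots,u_i\in(a/2,y)$ and $Q^j$ by variables $w_1,\dots,w_j\in(y,2b)$, with density $\rho=1/\prod u_l\prod w_l$. For fixed $(u,w)$, the variable $y$ runs from
\[
\alpha=\max(a,u_1,\dots,u_i)\quad\text{to}\quad\beta=\min(b,w_1,\dots,w_j).
\]
By Lemma~\ref{lem:NL}, $I_{ij}(y\psi')$ is the integral of $(\psi(\beta)-\psi(\alpha))\rho H$ over the region $\alpha<\beta$. Split the term with $\psi(\beta)$ according to which entry attains the minimum. Split the term with $\psi(\alpha)$ according to which entry attains the maximum. We obtain
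\begin{align*}
I_{ij}(y\psi')={}&\psi(b)(\log2)^jH\LL(2b/a)^i+j\,I_{i,j-1}(\psi)\\
&-\psi(a)(\log2)^iH\LL(2b/a)^j-i\,I_{i-1,j}(\psi),
\end{align*}
where the second line is absent if $a=0$.

This splitting is valid in $\G(M)$, because each piece is $M$-integrable. Indeed, with $|\psi|$ in place of $\psi$, the boundary terms are dominated by $B_b$ and $B_a$, and the other terms are dominated by $M$ by Remark~\ref{rem:mono}. The boundary terms are boxes up to sign, or zero. The other terms lie in $\G_0(M)$ by the inductive hypothesis.
\end{proof}

\begin{lem}\label{lem:onevar}
Let $f>0$ and $g_1,\dots,g_k\ge2$ be definable on $J\sub R$, with $k\le n-2$. If $I=\la J,f\LL(g_1)\cdots\LL(g_k)\ra$ has finite volume, then it is reducible.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:prep} and substitution, we may assume that $J=(a,b)$, $f=cy^{q-1}e^V$ and $g_j=c_jy^{q_j}e^{V_j}$, as in that lemma. If $q_j>0$ then $a>0$, since $g_j\ge2$. Put
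\[
m_j=(2y/a)^{q_j}\ \text{ if }q_j>0,\qquad m_j=(2b/y)^{-q_j}\ \text{ if }q_j\le0 .
\]
Then $g_j=h_jm_je^{V_j}$ for a constant $h_j$. By moving a real factor into $h_j$, we may assume that $V_j\le-|q_j|\log4$. At some point of $(a,b)$ we have $m_j\le4^{|q_j|}$, and so $h_j\ge2$. Also $g_j\le h_jm_j\le g_j^N$.

By Remark~\ref{rem:mono} and Lemma~\ref{lem:log},
\[
I\asymp\Bigl\la(a,b),\ cy^{q-1}\prod_j\bigl(\LL(h_j)+\LL(m_j)\bigr)\Bigr\ra,
\]
and $\LL(m_j)$ is $|q_j|P$ or $|q_j|Q$. The right side is a sum of classes $M$ as in Lemma~\ref{lem:special}. So $I\asymp B$ for a finite sum of boxes $B$.

Lemma~\ref{lem:log} also gives $\LL(g_j)+(-V_j)=\LL(h_j)+\LL(m_j)$. Use this to eliminate the factors $\LL(g_j)$ one at a time. All terms that arise are $I$-integrable, by Remark~\ref{rem:mono}. So in $\G(I)$ the class $I$ is a sum of terms $I_{i'j'}(\phi)$, for various $H$, with $\phi\in cy^q\cA$ and $I_{i'j'}(cy^q)\lesssim I$. Each of these lies in $\G_0(I)$ by Lemma~\ref{lem:special}.
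\end{proof}

\begin{prop}\label{prop:gen}
Every $X\in\V_n$ is reducible. Hence $\G_0(A)=\G(A)$ for all $A$.
\end{prop}

\begin{proof}
We use induction on $n$, for all models at once. If $n=1$, a nonzero class is that of a bounded interval, which is a box.

Let $n>1$ and $X\sub R^n$. Consider the fibers $X_y\sub R^{n-1}$ over the first coordinate. The set $E$ of those $y$ for which $X_y$ has infinite volume is definable by Fact~\ref{fact:clr}. It is finite by Fubini's theorem in $\sR$.

Let $y\notin E$ lie in an elementary extension of $R$. By the inductive hypothesis over $R\la y\ra$, there are finite sums of boxes $B,B^+,B^-$ and a class $Z$ such that
\begin{equation}\label{eq:fib}
X_y\asymp B,\qquad X_y+B^-+Z=B^++Z,\qquad B^++B^-+Z\lesssim X_y .
\end{equation}
These relations are witnessed by finitely many integers, sets and equidecompositions. The sets and maps are defined by formulas over $R$ with parameter $y$. That these formulas witness \eqref{eq:fib} is a first-order condition on $y$. By compactness, $R\smallsetminus E$ has a finite definable partition such that, on each part $J$, the witnesses form definable families.

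A definable family of equidecompositions in dimension $n-1$, indexed by $J$, is an equidecomposition in dimension $n$, because its Jacobian matrix is block triangular. So \eqref{eq:fib} holds in $\V_n$ for the total spaces over $J$. The total space of a family of boxes is a class as in Lemma~\ref{lem:onevar}, and hence is reducible. It follows that the part of $X$ over $J$ is reducible. Therefore so is $X$.
\end{proof}

\section{The universal volume}\label{sec:vol}

\subsection{Monomials}

Define the volume of a box by
\[
\vol\bigl(c\LL(g_1)\cdots\LL(g_k)\bigr)=c\Log g_1\cdots\Log g_k\in\cL(R).
\]
By Proposition~\ref{prop:gen}, every $X\in\V_n$ satisfies an equation $X+B^-+Z=B^++Z$, where $B^\pm$ are finite sums of boxes. We put $\vol X=\vol B^+-\vol B^-$.

\begin{lem}\label{lem:vol}
This gives a well-defined homomorphism $\vol:\V_n\fun\cL(R)$. For every elementary embedding $R\fun\sR$, the map $\cL(R)\fun\sR$ given by $\Log g\mapsto\log g$ sends $\vol X$ to $\vol^*X$.
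\end{lem}

\begin{proof}
By transfer, $\vol^*$ is additive, is invariant under equidecompositions, and has the expected value on boxes. So the second statement holds for any choice of equation. Two equations for $X$ are witnessed over a common finitely generated submodel $R_0$. The embedding of Lemma~\ref{lem:emb} is injective on $\cL(R_0)$, so both equations give the same value. Additivity is clear.
\end{proof}

For the next two lemmas, let $R$ be finitely generated. Fix $g_1,\dots,g_r$ as in Notation~\ref{nota:basis} and an embedding as in Lemma~\ref{lem:emb}. We identify $\cL(R)$ with $R[\ell]\sub\sR$. A \emph{monomial} is a box of the form $c\LL^\beta=c\prod_i\LL(g_i)^{\beta_i}$.

Remark~\ref{rem:mono} has two consequences. First, for every box $B$ there is a monomial $M\asymp B$. Second, by Lemma~\ref{lem:emb}(2),
\begin{equation}\label{eq:comm}
\text{monomials $M,M'$ with commensurable volumes satisfy $M\asymp M'$.}
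\end{equation}

\begin{lem}\label{lem:expand}
Let $X\lesssim A$ and $\vol X=\sum_\beta c_\beta\ell^\beta$. Then $|c_\beta|\LL^\beta\lesssim A$ whenever $c_\beta\ne0$, and $X=\sum_\beta c_\beta\LL^\beta$ in $\G(A)$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:gen}, $X$ is a signed sum in $\G(A)$ of boxes dominated by $A$. Consider a factor $\LL(h)$ of such a box. If $h\in\OO$, absorb the factor into the coefficient. Otherwise write $h=u\prod g_i^{q_i}$ with $u\in\OO^\times$. By the choice of the basis, $g_i\le h^N$ whenever $q_i\ne0$. Move the factors that are less than $1$ to the other side and apply Lemma~\ref{lem:log}. This gives
\[
\LL(h)=\log u+\sum_i q_i\LL(g_i)
\]
in $\G(A)$, and all the resulting terms are $A$-integrable by Remark~\ref{rem:mono}.

So $X$ is a signed sum in $\G(A)$ of monomials dominated by $A$. Collecting terms gives $X=\sum c'_\beta\LL^\beta$ with $|c'_\beta|\LL^\beta\lesssim A$. Taking volumes and using Lemma~\ref{lem:emb}(1), we find $c'_\beta=c_\beta$.
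\end{proof}

\begin{lem}\label{lem:dom}
If $\vol X=\vol Y$, then $X\lesssim Y$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:gen}, $X\asymp M'+M''$, where $M'$ is a finite sum of monomials dominated by $Y$, and $M''$ is a finite sum of monomials none of which is dominated by $Y$. Suppose for contradiction that $M''\ne0$.

Write $X=(M'+M'')/N+W$. By refinement, $W=W'+W''$ with $W'\lesssim M'$ and $W''\lesssim M''$. Put $X'=M'/N+W'$ and $X''=M''/N+W''$. Then
\[
X=X'+X'',\qquad X'\lesssim Y,\qquad X''\asymp M''.
\]
Let $\vol X''=\sum c_\beta\ell^\beta$. This polynomial equals $\vol Y-\vol X'$. So Lemma~\ref{lem:expand}, applied to $Y$ and to $X'$ with $A=Y$, shows that each $|c_\beta|\LL^\beta$ is dominated by $Y$.

The same lemma with $A=X''$ shows that $|c_\beta|\ell^\beta\le N\vol X''$ in $\sR$. The terms $c_\beta\ell^\beta$ add up to $\vol X''>0$. Hence some $|c_\beta|\ell^\beta$ is commensurable with $\vol X''$.

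On the other hand, $\vol X''$ is commensurable with $\vol M$, where $M$ is a monomial of $M''$ of largest volume. By \eqref{eq:comm}, $M\asymp|c_\beta|\LL^\beta\lesssim Y$. This contradicts the choice of $M''$.
\end{proof}

\subsection{The main theorems}

The maps $X\mapsto X\times(0,1)$ form a direct system $\V_1\fun\V_2\fun\cdots$. Its limit $\V_*$ is a semiring under cartesian product.

\begin{thm}\label{thm:main}
Let $R$ be any model of $\Tan$. For each $n\ge1$, the homomorphism
\[
\vol:\V_n\fun\cL(R)
\]
is injective. It induces an isomorphism from the groupification of $\V_n$ onto the group of polynomials of degree less than $n$. Consequently $\V_n$ is cancellative, the maps $\V_n\fun\V_{n+1}$ are injective, and the groupification of $\V_*$ is isomorphic to the ring $\cL(R)$.
\end{thm}

\begin{proof}
Suppose that $\vol X=\vol Y$. Passing to a submodel over which $X$ and $Y$ are defined, we may assume that $R$ is finitely generated. By Lemma~\ref{lem:dom}, $X\asymp Y$. By Lemma~\ref{lem:expand}, $X$ and $Y$ have the same expansion in $\G(X)$. So $X+Z=Y+Z$ for some $Z\lesssim X\asymp Y$. Lemma~\ref{lem:cancel} gives $X=Y$.

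The volumes of boxes generate exactly the polynomials of degree less than $n$. Finally, $\vol$ is multiplicative and commutes with the maps of the direct system. This is true of $\vol^*$, and it can be checked over a finitely generated submodel by Lemmas~\ref{lem:emb} and~\ref{lem:vol}.
\end{proof}

\begin{thm}\label{thm:fam}
Let $S\sub\R^m$ and $X,Y\sub S\times\R^n$ be subanalytic, and suppose that all fibers $X_s$, $Y_s$ have finite volume. The following are equivalent.
\begin{enumerate}[(1)]
\item $X_s$ and $Y_s$ have the same Lebesgue measure for every $s\in S$.
\item There is a subanalytic set $F\sub S\times\R^n\times\R^n$ such that, for every $s\in S$, the fiber $F_s$ is the graph of an equidecomposition from $X_s$ to $Y_s$.
\end{enumerate}
\end{thm}

\begin{proof}
That (2) implies (1) is the change of variables formula. Assume (1). Let $s$ be a point of $S$ in an elementary extension of $\R_{\mathrm{an}}$. Embed $R=\R\la s\ra$ into $\sR$ as in Lemma~\ref{lem:emb}. By transfer, $\vol^*X_s=\vol^*Y_s$. The embedding is injective on $\cL(R)$, so $\vol X_s=\vol Y_s$.

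By Theorem~\ref{thm:main}, some formula with parameter $s$ defines an equidecomposition from $X_s$ to $Y_s$. This is a first-order property of $s$. By compactness, finitely many formulas suffice for all $s\in S$, and we glue them along a subanalytic partition of $S$.
\end{proof}

This identifies the constructible functions of \cite{CM} with a Grothendieck group.

\begin{cor}
Consider the semigroup of subanalytic families over $S$ of subsets of $\R^n$ of finite volume, up to subanalytic families of equidecompositions. Volume identifies its groupification with the group of finite sums of functions
\[
f\log g_1\cdots\log g_k,\qquad k<n,
\]
where $f$ and $g_j>0$ are subanalytic functions on $S$.
\end{cor}

\begin{proof}
Injectivity follows from Theorem~\ref{thm:fam}. Every volume function has the stated form, by Proposition~\ref{prop:gen} and compactness. Conversely, partition $S$ according to the signs of $f$ and of the $g_j-1$. On each part, the displayed function is, up to sign, the volume of a family $|f|\prod\LL(g_j^{\pm1})$.
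\end{proof}

For the prototype of \cite{Yin1} the image of $\vol$ is as large as it can be. Suppose that $\Gamma\cong\Q$. Let $t>0$ be infinitesimal and put $\ell=\Log(1/t)$, so that $\cL(R)=R[\ell]$. Order this ring by $\R<\ell<t^{-\varepsilon}$ for all rational $\varepsilon>0$. This is the order induced by every elementary embedding into $\sR$.

\begin{thm}\label{thm:rk1}
Suppose that $\Gamma\cong\Q$, as is the case for $R=\R((t^{\Q}))$. Then $\vol$ is an isomorphism from $\V_n$ onto $\{p\in R[\ell]:p\ge0,\ \deg p<n\}$. In particular, $X\le Y$ if and only if $\vol X\le\vol Y$.
\end{thm}

\begin{proof}
Volumes are nonnegative by Lemma~\ref{lem:vol}. Conversely, let $p>0$ have dominant term $c\ell^d$, so that $c>0$. Put $\LL=\LL(1/t)$. Every other term $c'\ell^k$ satisfies one of two conditions: either $k<d$ and $|c'|\le Nc$, or $|c'|\le ct^\varepsilon$ for some rational $\varepsilon>0$.

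We claim that $n|c'|\LL^k\le c\LL^d$ in $\V_n$. In the first case this holds because $\LL\ge N$ for all $N$. In the second case Lemma~\ref{lem:log}(3) gives $|c'|\LL^k\lesssim ct^{\varepsilon/2}$, and the claim follows because $t^{\varepsilon/2}$ is infinitesimal.

So the sum of the boxes corresponding to the negative terms of $p$ embeds into $c\LL^d$. Its complement, together with the boxes corresponding to the other positive terms, has volume $p$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}
With two parameters, positivity no longer characterizes volumes. The function $(s_1-\log s_2)^2$ is nonnegative, but its zero set is not subanalytic. The zero set of a volume function is subanalytic, being the set of $s$ with $\dim X_s<n$.
\end{rem}

\section{Semialgebraic sets in the plane}

Now let $n=2$, and let $R$ be the ordered field $k=\R\cap\Qb$. All semialgebraic sets and maps in this section are defined over $k$, and we identify them with their real points. Let $\mathbf1$ be the class of the unit square.

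\subsection{Path integrals}

\begin{lem}\label{lem:arch}
Every nonzero $X\in\V_2$ is a finite sum of classes $\la(0,b),f\ra$, with $f$ positive and analytic on $(0,b]$. Moreover $X\asymp\mathbf1$.
\end{lem}

\begin{proof}
For the first assertion, use Lemma~\ref{lem:rules}, cut the intervals, and apply translations, reflections and $x\mapsto1/x$. By Puiseux's theorem and the finiteness of the area, $f\le Nx^q$ for some rational $q>-1$. By Lemma~\ref{lem:NL}, $\la(0,b),Nx^q\ra$ is the class of a rectangle. So $X\lesssim\mathbf1$. Since $X$ contains a square, also $\mathbf1\lesssim X$.
\end{proof}

Thus $\G=\G(\mathbf1)$ is the groupification of $\V_2$. It is a $k$-vector space by scaling, and area is a $k$-linear map $\G\fun\R$.

Let $\eta$ be a continuous semialgebraic $1$-form on a semialgebraic manifold, and let $\sigma$ be a continuous semialgebraic path in that manifold, parametrized by $[0,1]$. Such a path has finite length, so we may define
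\[
\{\sigma,\eta\}=\la(0,1),\ \eta(\sigma')\ra\in\G .
\]
This is $k$-linear in $\eta$ and compatible with pullback. It is additive under concatenation, invariant under reparametrization, and changes sign when the path is reversed. By Lemma~\ref{lem:NL}, a semialgebraic $C^1$ function $F$ satisfies
\begin{equation}\label{eq:exact}
\{\sigma,dF\}=\bigl(F(\sigma(1))-F(\sigma(0))\bigr)\mathbf1 .
\end{equation}

Lemma~\ref{lem:NL} would prove Green's formula only in $\V_3$. The next argument stays in the plane.

\begin{lem}\label{lem:cauchy}
Let $\eta=P\,dx+Q\,dy$ be a closed semialgebraic $C^1$ form on an open rectangle $U$ with sides parallel to the axes. Then $\{\sigma,\eta\}=0$ for every closed semialgebraic path $\sigma$ in $U$.
\end{lem}

\begin{proof}
Let $\Delta\sub U$ be a closed region of one of two kinds: a rectangle with sides parallel to the axes, or a triangle bounded by a horizontal segment, a vertical segment and the graph of a continuous strictly monotone semialgebraic function. The maps
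\[
F_1=(x,P),\qquad F_2=(Q,y)
\]
have the same Jacobian determinant $\delta=\partial_yP=\partial_xQ$.

Partition $\Delta\cap\{\delta\ne0\}$, up to a null set, into finitely many open sets $\Delta_l$ on which $\delta$ has a constant sign $\varepsilon_l$ and $F_\nu$ is injective. Put $\Sigma_\nu=\sum_l\varepsilon_lF_\nu(\Delta_l)\in\G$. This does not change when the partition is refined. On a common refinement, $F_2\circ F_1^{-1}$ is an equidecomposition from $F_1(\Delta_l)$ to $F_2(\Delta_l)$. Hence $\Sigma_1=\Sigma_2$.

Write $\Delta=\{x_0\le x\le x_1,\ \alpha(x)\le y\le\beta(x)\}$, and decompose it into cells on which $\delta$ has constant sign. If the sign is not zero, $F_1$ maps the cell between $\alpha'$ and $\beta'$ bijectively onto the region between $P(x,\alpha'(x))$ and $P(x,\beta'(x))$. If the sign is zero, these two functions agree. Summing over the cells gives
\[
\Sigma_1=\la(x_0,x_1),\ P(x,\beta(x))-P(x,\alpha(x))\ra=-\{\partial\Delta,P\,dx\},
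\]
where $\partial\Delta$ is oriented counterclockwise. Exchanging the coordinates gives $\Sigma_2=\{\partial\Delta,Q\,dy\}$. Therefore $\{\partial\Delta,\eta\}=0$.

A semialgebraic path is a finite concatenation of constant paths, horizontal segments, vertical segments and strictly monotone arcs. Using triangles, we may replace each arc by two segments. The resulting closed polygon is a signed sum of boundaries of rectangles in $U$.
\end{proof}

\subsection{Periods of curves}

Let $C$ be a smooth affine curve over $\Qb$, and let $D\sub C(\Qb)$ be finite. The space $H^1_{\mathrm{dR}}(C,D)$ is the cokernel of
\[
\OO(C)\fun\Omega^1(C)\oplus\Qb^{D},\qquad F\longmapsto(dF,F|_D).
\]
The period of a class $(\omega,\lambda)$ on $\sigma\in H_1(C(\C),D;\Q)$ is $\int_\sigma\omega-\lambda(\partial\sigma)$.

Let $\mathcal P$ be the direct sum of the spaces $H^1_{\mathrm{dR}}(C,D)\otimes_{\Q}H_1(C(\C),D;\Q)$ over all such pairs, modulo the relations $h^*\eta\otimes\sigma=\eta\otimes h_*\sigma$ for morphisms of pairs $h$. The following theorem supplies all the transcendence that we need.

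\begin{fact}[{Huber and W\"ustholz \cite[Theorem~13.3]{HW}}]\label{fact:hw}
The period map $\mathcal P\fun\C$ is injective.
\end{fact}

\begin{thm}\label{thm:plane}
Let $X,Y\sub\R^2$ be semialgebraic sets over $\R\cap\Qb$ with the same finite area. Then there is a semialgebraic equidecomposition from $X$ to $Y$, defined over $\R\cap\Qb$.
\end{thm}

\begin{proof}
Put $\G_{\Qb}=\G\otimes_k\Qb=\G\oplus i\G$. Area extends to a $\Qb$-linear map $\G_{\Qb}\fun\C$. We construct a surjection $\Pi:\mathcal P\fun\G_{\Qb}$ whose composition with area is the period map.

For a semialgebraic path $\sigma$ in $C(\C)$ and $\omega\in\Omega^1(C)$, put
\[
\{\sigma,\omega\}=\{\sigma,\operatorname{Re}\omega\}+i\{\sigma,\operatorname{Im}\omega\}.
\]
This is $\Qb$-linear in $\omega$, and we extend it linearly to chains. The surface $C(\C)$ is covered by semialgebraic charts onto rectangles, in which $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ are closed.

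By semialgebraic triangulation, $H_1(C(\C),D;\Q)$ is computed by semialgebraic singular chains. After barycentric subdivision, every $2$-simplex lies in a chart. So by Lemma~\ref{lem:cauchy}, $\{\sigma,\omega\}$ depends only on the homology class of $\sigma$. Put
\[
\Pi\bigl((\omega,\lambda)\otimes\sigma\bigr)=\{\sigma,\omega\}-\lambda(\partial\sigma)\mathbf1 .
\]
By \eqref{eq:exact}, this vanishes when $(\omega,\lambda)=(dF,F|_D)$. It is bilinear and respects morphisms of pairs. So $\Pi$ is well defined on $\mathcal P$, and its composition with area is the period map.

For surjectivity, take a generator $\la(0,b),f\ra$ as in Lemma~\ref{lem:arch}. Let $\overline C$ be the smooth projective curve with function field $\Qb(x,f)$. The graph of $f$ lifts to a continuous semialgebraic path $\sigma$ in $\overline C(\C)$, with endpoints in $\overline C(\Qb)$. The rational form $\omega=f\,dx$ has no pole on $\sigma$, even at an endpoint, because a pole would make $\int_\sigma|\omega|=\int_0^bf\,dx$ infinite.

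Remove from $\overline C$ the poles of $\omega$ and one more algebraic point off $\sigma$. This gives an affine curve $C$. Let $D$ be the set of endpoints of $\sigma$. Then $\Pi((\omega,0)\otimes\sigma)=\la(0,b),f\ra$. Hence $\Pi$ is surjective.

By Fact~\ref{fact:hw}, area is therefore injective on $\G_{\Qb}$, and so on $\G$. It follows that $X+Z=Y+Z$ for some $Z\in\V_2$. If the common area is $0$, both sets are null. Otherwise $Z\lesssim\mathbf1\asymp X\asymp Y$ by Lemma~\ref{lem:arch}, and Lemma~\ref{lem:cancel} gives $X=Y$.
\end{proof}

\end{document}
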